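# Percolation Can Create and Destroy Positive Speed on Cayley Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benjamini, Lyons and Schramm proved that simple random walk has positive speed on the infinite Bernoulli percolation clusters of a nonamenable Cayley graph. They conjectured that, on an arbitrary Cayley graph, the clusters have positive speed exactly when the graph does. We disprove both implications. For every $p<1$ close enough to $1$, there is a Cayley graph of zero speed whose infinite $p$-cluster has positive speed, and one of positive speed whose infinite $p$-cluster has zero speed.

The same construction shows that the Liouville property of a finitely generated group can depend on the finite symmetric generating set.

## 1. Introduction

On which Cayley graphs does random walk on a percolation cluster escape at a linear rate? In **$p$-Bernoulli percolation**, the edges of a graph are declared open independently with probability $p$, and the components of the open subgraph are the **clusters**. The **speed** of a walk $\langle X_t\rangle$ is $\lim_t\operatorname{dist}(X_0,X_t)/t$. A graph is **Liouville** if all its bounded harmonic functions are constant. For Cayley graphs and for their clusters, the Liouville property is equivalent to zero speed of simple random walk.

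Benjamini, Lyons and Schramm (1999), cited below as BLS, proved that the speed is positive on all infinite clusters of a nonamenable Cayley graph (their Theorem 1.3). This extends to supercritical percolation on every nonamenable transitive graph by results of Virág (2000) and Hermon and Hutchcroft (2021).

For general Cayley graphs, BLS conjectured that percolation preserves positive speed (Conjecture 1.4) and also zero speed (Conjecture 1.5). Chen and Peres (2004) proved results of this kind for lamplighter groups. Two related properties are now known to pass to supercritical clusters of every transitive graph: transience (Diskin, Easo, Radhakrishnan, Sudakov and Tassion 2026) and anchored isoperimetry (Diskin, Lichev, Radhakrishnan, Sudakov and Verhoeven 2026).

We settle both speed conjectures in the negative. First, the conclusion of the BLS theorem can hold even on a Liouville graph.

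**Theorem 1.1.** *There is $p_0<1$ such that for every $p\in(p_0,1)$, there is a Cayley graph on which simple random walk has zero speed, but on whose infinite $p$-cluster it has positive speed a.s.*

Second, the hypothesis of nonamenability in that theorem cannot be weakened to positive speed.

**Theorem 1.2.** *For every $p\in(p_0,1)$, there is a Cayley graph on which simple random walk has positive speed, but on whose infinite $p$-cluster it has zero speed a.s.*

(See Theorem 6.1.) BLS observed that their conjecture on monotonicity of asymptotic entropy implies Conjecture 1.5, so it fails too. Its analogue for finite graphs was disproved by Lyons and White (2023).

The **stability problem** asks whether the Liouville property of a Cayley graph depends only on the group. T. Lyons (1987) showed, with nontransitive examples, that the property is not invariant under quasi-isometries. Erschler and Frisch (2022) proved stability for linear groups of positive characteristic; see Gournay (2026) for a recent account. Our construction answers this question as well.

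**Theorem 1.3.** *There is an elementary amenable group with two finite symmetric generating sets such that one Cayley graph is Liouville and the other is not.*

The proofs have three parts. In Section 3, we attach subspaces to the points of a lattice. They are almost independent along a random walk with one covariance, and almost entirely redundant along a walk with another. This is the main new ingredient. In Section 4, we show that percolation changes a ratio of two diffusivities, and we prove a homogenization theorem that is uniform in the group. In Sections 5 and 6, we use the subspaces as lamps at infinitely many scales, so that this ratio decides whether entropy grows linearly.

Several tools are borrowed. Following the points of a Schreier graph in a permutational wreath product is the method of Bartholdi and Erschler (2012) and Amir and Virág (2017). Placing generators of auxiliary groups at distant points goes back to Neumann and Neumann (1959); Brieussel and Zheng (2021) used a related construction to prescribe speed. Our lower bound on entropy is in the spirit of Erschler and Frisch (2022). The environment chain and its correctors come from Kipnis and Varadhan (1986) and De Masi, Ferrari, Goldstein and Wick (1989). The proof of Theorem 4.5 adapts the classical single-defect calculation for resistor networks (see Kirkpatrick 1973).

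## 2. Notation and Background

**Admissible groups and models.** Let $F$ be cyclic of order $q$, an absolute constant chosen in Theorem 4.5. Let $\Gamma_0$ be a group with six marked generators $a,b,\sigma_1,\sigma_2,\sigma_3,\tau$. We call
$$\Gamma=\Gamma_0\times F\times\mathbb Z^2$$
**admissible** if these generators and their inverses are twelve distinct elements, and the exponent sums of $a$ and $b$ define homomorphisms $\xi_a,\xi_b:\Gamma\to\mathbb Z$. The identity is $o$. With $e_1,e_2$ the standard basis of $\mathbb Z^2$, put
$$S=\{a,\sigma_1,\sigma_2,\sigma_3,\tau,e_1,e_2\}^{\pm1}\cup b^{\pm1}F,\qquad S'=S\cup a^{\pm1}F.$$

A **model** is one of the pairs $(S,p)$ with $p_1\le p\le1$, or the pair $(S',1)$; the constant $p_1<1$ is fixed below. A model specifies a right Cayley graph and a percolation $\omega$, with law $\mathbf P_p$, for every admissible group at once. In arguments valid for all models, $S$ denotes the generating set of the model. Unless stated otherwise, constants $c,C$ depend only on $q$.

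We write $\Gamma_n\to\Gamma$ if, for every radius, the labelled balls of that radius eventually agree. Every sequence of admissible groups has a subsequence converging to an admissible group.

**Planes and detours.** The cosets of $\mathbb Z^2$ are **planes**. For $p$ near $1$, the open edges inside a plane form exactly one infinite cluster, its **core**. Let $\phi(x)$ be the first core vertex among $x,xe_1,xe_1^2,\dots$.

For $s\in S$, consider the planes of $x$ and $xs$ together with the edges $[xz,xzs]$, $z\in\mathbb Z^2$. This graph is $\mathbb Z^2$ or two joined copies of it, whatever $\Gamma$ is. Call $z$ good if all edges of this graph at $xz$ and $xzs$ are open.

The Peierls argument gives an absolute $p_1<1$ such that the following holds for $p\ge p_1$. We have $\mathbf P_p[\phi(x)\ne x]\le C(1-p)^2$. Outside an event of probability $Ce^{-ck}$, there is a circuit of good sites around $x$ between radii $k/2$ and $k$, and every such circuit is joined to infinity by good sites.

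Let the **detour** $\gamma(x,s)$ be a simple open path from $\phi(x)$ to $\phi(xs)$ in this graph. Choose it in the smallest possible box about $x$, breaking ties by a fixed rule. Then:

> **(2.1)** Outside an event of probability $Ce^{-ck}$, the detour $\gamma(x,s)$ equals a path that lies in, and is determined by, the box of radius $k$ about $x$.

In particular, all cores belong to one cluster $K$. We write $\mathbf P,\mathbf E$ for probability and expectation conditioned on $o\in K$.

A function of $\omega$ is **local** if it depends only on finitely many planes and the edges between them. If $\Gamma_n\to\Gamma$, then a local function for $\Gamma$ makes sense for $\Gamma_n$ when $n$ is large, with the same law.

> **(2.2)** Outside an event of probability $e^{-ck}$, if $o\in K$, then $o$ is joined to a core within the planes at distance at most $k$ from $o$.

Indeed, reveal the planes in order of distance. Each time the cluster of $o$ first reaches a new distance, a chosen entry vertex belongs to the core of its unrevealed plane with probability at least $c$. It follows from (2.2) that $\mathbf E f$ converges along $\Gamma_n\to\Gamma$ for each integrable local $f$.

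**Speed and entropy.** The **delayed walk** $\langle X_t\rangle$ starts at $o$. At each step it picks $s\in S$ uniformly and moves from $x$ to $xs$ if that edge is open. Under $\mathbf P$, the chain $X_t^{-1}\omega$ is stationary and reversible. Let $H(X_t)$ denote the entropy of $X_t$ under $\mathbf P$, without conditioning on $\omega$.

**Lemma 2.1 (Entropy Criterion).** *Let $\Gamma$ be admissible and amenable. If $\liminf H(X_t)/t=0$, then a.s. $K$ is Liouville and simple random walk on $K$ has zero speed. Otherwise, a.s. $K$ is not Liouville and the speed is positive.*

*Proof.* By Burton and Keane (1989), $K$ is the only infinite cluster. By BLS, Lemmas 4.2 and 4.6, and ergodicity, the speed is an a.s. constant, which vanishes iff $K$ is Liouville. Delaying the walk does not affect whether the speed vanishes. Writing $|x|$ for word length, we have
$$\frac{\mathbf E|X_t|^2}{2t}-\log2\le H(X_t\mid\omega)\le H(X_t)\le\log(t+1)+\mathbf E|X_t|\log|S|.$$
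The first inequality comes from the bound $p_t(o,x)\le2e^{-|x|^2/2t}$ of Carne (1985), and the last from counting. ∎

## 3. Subspaces Along a Random Walk

In this section and in Sections 5 and 6, vector spaces are over $\mathbb F_3$.

Let $\zeta\in\mathbb Z^d$ have independent coordinates, equal to $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$. For $\alpha\in(0,1)$, let $\langle Z_j\rangle$ be the random walk on $\mathbb Z^{2d}$ from $0$ whose step is $(\zeta,0)$ with probability $\alpha$ and $(0,\zeta)$ otherwise.

Let $\Lambda$ be the group of maps of $(\mathbb Z/n)^{2d}$ that have the form $x\mapsto\pm x+j$ in each coordinate. Let $\Lambda_0$ be the stabilizer of $0$. If $W$ is a $\Lambda_0$-invariant subspace of a representation of $\Lambda$, then $W_{\lambda(0)}:=\lambda W$ is well defined.

**Theorem 3.1 (A Representation That Detects $\alpha$).** *Let $I,J\subset(0,1)$ be disjoint compact intervals and $\epsilon>0$. There are integers $d,n,T\ge3$ with the following property. For every large $N$, there are a finite-dimensional representation $V$ of $\Lambda$ and a $\Lambda_0$-invariant subspace $W$ of dimension $N$ such that*
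$$\mathbf E\dim\Bigl(W\cap\sum_{1\le j<\nu}W_{Z_j}\Bigr)\quad\begin{cases}\le\epsilon N&\text{for }\alpha\in I,\\ \ge(1-\epsilon)N&\text{for }\alpha\in J.\end{cases}$$
*Here $\nu\ge1$ is an independent geometric random variable of mean $T$.*

A **rank function** on a finite set is a positive rational multiple of $A\mapsto\dim\sum_{x\in A}U_x$, where the $U_x$ are subspaces of a finite-dimensional space. Sums of rank functions are rank functions. Put
$$\Psi(s,t):=1-(1-s)_+(1-t)_+.$$
This equals $s+t-st$ when $s,t\in[0,1]$, and
$$|\Psi(s,t)-(s+t-st)|\le(s+t)^3\qquad(s,t\ge0).\tag{3.1}$$
What matters is that there is no $s^2$ or $t^2$ term.

**Lemma 3.2 (Truncation and Tensor Product).** *If $f$ and $g$ are rank functions, then so is $\Psi(f,g)$.*

*Proof.* Taking copies of the subspaces, write $f(A)=m^{-1}\dim\sum_{x\in A}U_x$ with $m$ an integer. Extend scalars to a large finite field. Some linear map to an $m$-dimensional space has maximal rank on each of the finitely many sums, since this only requires finitely many nonzero polynomials not to vanish. (This is the usual truncation from matroid theory.)

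Restricting scalars again, we get subspaces $U'_x\subset V'$ with $\dim\sum_{x\in A}U'_x/\dim V'=\min(f(A),1)$. Construct $U''_x\subset V''$ from $g$ in the same way. Then the subspaces $U'_x\otimes V''+V'\otimes U''_x$ represent $\Psi(f,g)$, because codimensions multiply. ∎

Let $\mathcal R$ be the class of functions on finite subsets of $\mathbb Z^{2d}$ of the form
$$f(A)=\sum_{x\in\mathbb Z^{2d}}g\bigl((A-x)\cap Q_0\bigr),\qquad f(\{0\})=1,\tag{3.2}$$
where $g$ is a rank function on a finite set $Q_0$. Adding a point to $A$ increases $f$ by an amount in $[0,1]$ that depends only on the part of $A$ within a bounded distance of that point. Let $\Delta_j$ be the increase when $Z_j$ is added to $\{Z_{j+1},Z_{j+2},\dots\}$, and set
$$\rho_\alpha(f):=\mathbf E\Delta_0=\lim_{t\to\infty}t^{-1}\mathbf Ef(\{Z_0,\dots,Z_{t-1}\}).$$

For $d\ge3$, the local central limit theorem shows that the Green function of $Z$ at $u=(u_1,u_2)$ is asymptotic, as $|u|\to\infty$, to
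$$g_\alpha(u)=c_d\bigl(\alpha(1-\alpha)\bigr)^{-d/2}\Bigl(\frac{|u_1|^2}{\alpha}+\frac{|u_2|^2}{1-\alpha}\Bigr)^{1-d},$$
uniformly for $\alpha\in I\cup J$. Fix $u\in\mathbb Z^{2d}$ with $\|u\|_\infty\ge2$, and put
$$\beta(\alpha):=\int_{[0,1]^{2d}}\int_{[0,1]^{2d}}g_\alpha(u+y-x)\,dx\,dy.$$

**Lemma 3.3 (One Scale).** *There is $C=C(d,I,J)$ such that for every $f\in\mathcal R$ and every integer $k\ge1$, some $\tilde f\in\mathcal R$ satisfies*
$$\Bigl|\rho_\alpha(\tilde f)-\rho_\alpha(f)+\frac{\beta(\alpha)\rho_\alpha(f)^2}{k}\Bigr|\le\frac C{k^2}\qquad(\alpha\in I\cup J).$$

*Proof.* Let $Q=\{0,\dots,\ell-1\}^{2d}$ and $Q'=Q+\ell u$. Define
$$\tilde f(A):=\frac{k\ell^2}{2\ell^{2d}}\sum_x\Psi\Bigl(\frac{f(A\cap(x+Q))}{k\ell^2},\frac{f(A\cap(x+Q'))}{k\ell^2}\Bigr).$$
By Lemma 3.2, $\tilde f\in\mathcal R$. Below, $t\to\infty$ first and then $\ell\to\infty$, and all estimates are uniform in $\alpha$. Write $\rho=\rho_\alpha(f)$.

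Let $O_x$ be the number of $j<t$ with $Z_j\in x+Q$, and let $r_x=f(\{Z_j:j<t\}\cap(x+Q))$. Define $O'_x,r'_x$ using $Q'$. For an array $a_x$, put $\operatorname{Av}(a):=(t\ell^{2d})^{-1}\sum_x\mathbf Ea_x$.

From any starting point, the walk spends expected time at most $C\ell^2$ in a translate of $Q$. The Markov property and the Green function asymptotics therefore give
$$\operatorname{Av}(O)=1,\qquad\operatorname{Av}(O^3)\le C\ell^4,\qquad\operatorname{Av}(OO')=(2\beta(\alpha)+o(1))\ell^2.\tag{3.3}$$

We claim that $\operatorname{Av}|r-\rho O|=o(1)$. Compute $r_x$ by adding the points in reverse time order. The increment at time $j$ equals $\Delta_j$ unless $Z_j$ is within a bounded distance of the boundary of the cube, or the walk comes within a bounded distance of $Z_j$ after time $t-1$. These exceptions contribute $o(1)$.

It remains to bound the sum of $\Delta_j-\rho$ over the visits to the cube. Cut time into intervals of length $m$. For each interval, only a fraction $O(m/\ell)$ of the cubes that it meets fail to contain it. Hence
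$$\operatorname{Av}|r-\rho O|\le\mathbf E\Bigl|\frac1m\sum_{j<m}(\Delta_j-\rho)\Bigr|+o(1).$$
By uniform transience, $\Delta_0$ is approximated in $L^1$, uniformly in $\alpha$, by functions of finitely many steps. So the first term tends to $0$ uniformly as $m\to\infty$, which proves the claim.

Since $r\le O$ and $|r-\rho O|\le O$, Hölder's inequality now gives
$$\operatorname{Av}|rr'-\rho^2OO'|\le2\bigl(\operatorname{Av}|r-\rho O|\bigr)^{1/2}\operatorname{Av}(O^3)^{1/2}=o(\ell^2).$$
Substituting into the definition of $\tilde f$ and using (3.1) and (3.3), we obtain
$$\rho_\alpha(\tilde f)=\rho-\beta(\alpha)\rho^2/k+O(k^{-2})+o(1),$$
with an implied constant independent of $f$. Take $\ell$ large. ∎

*Proof of Theorem 3.1.* Fix a small $\delta>0$. Start with $f(A)=|A|$. Its rate $\rho^0_\alpha$ is the probability that $Z$ never returns to $0$. At least half of any $j$ steps have the same type, so
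$$\mathbf P[Z_j=0]\le\Bigl(4^{-i}\tbinom{2i}{i}\Bigr)^d,\qquad i=\lceil j/2\rceil.$$
Thus $\rho^0_\alpha\ge1-\delta$ for large $d$.

Suppose that $J$ lies to the right of $I$; the other case is symmetric. For $u=(u_1,0)$, the value $g_\alpha(u)$ is proportional to $\alpha^{-1}(\alpha/(1-\alpha))^{d/2}$. Taking $d$ and then $|u_1|$ large, we can find $s>0$ such that $s\beta\le\delta$ on $I$ and $s\beta\ge1/\delta$ on $J$.

Apply Lemma 3.3 successively $\lfloor sk\rfloor$ times. The rates follow Euler's scheme for $\rho'=-\beta\rho^2$, with step $1/k$ and local error $O(k^{-2})$. As $k\to\infty$, the final rate converges uniformly to
$$\frac{\rho^0_\alpha}{1+s\beta(\alpha)\rho^0_\alpha}.$$
Hence some $f\in\mathcal R$ has $\rho_\alpha(f)\ge1-3\delta$ on $I$ and $\rho_\alpha(f)\le2\delta$ on $J$. Choose $T$ so large that
$$\mathbf E\bigl[f(\{Z_0,\dots,Z_{\nu-1}\})-f(\{Z_1,\dots,Z_{\nu-1}\})\bigr]$$
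is within $\delta$ of $\rho_\alpha(f)$ throughout $I\cup J$.

Represent the function $g$ in (3.2) by subspaces $U_x\subset U$. For large $n$, regard $Q_0$ as a subset of $(\mathbb Z/n)^{2d}$, and put $U_x=0$ off $Q_0$. Let $V$ be the space of functions $\Lambda\to U$, on which $\Lambda$ acts by left translation. Let
$$W:=\{w\in V:w(\lambda)\in U_{\lambda^{-1}(0)}\text{ for all }\lambda\}.$$
Then $W_x=\bigoplus_\lambda U_{\lambda^{-1}(x)}$. If $\operatorname{diam}A+\operatorname{diam}Q_0<n$, it follows that $\dim\sum_{x\in A}W_x/\dim W$ is the average of $f$ over the images of $A$ under changes of coordinate signs. These changes preserve the law of $Z$. So for large $n$, the required inequalities hold with $5\delta$ for $\epsilon$ and with $N_0=\dim W$ for $N$.

For general $N$, take $\lfloor N/N_0\rfloor$ copies, and add to both $V$ and $W$ a trivial representation of the missing dimension. This changes the normalized expectation by at most $N_0/N$. ∎

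## 4. Diffusivities and Homogenization

Fix a model. Let $\Gamma_0$ act on the right on a countable set $Y$ with infinite orbits, and let $F\times\mathbb Z^2$ act trivially. The chain $(X_t^{-1}\omega,yX_t)$ is reversible for the product of $\mathbf P$ and counting measure. We write $\mathbf E_y$ when it starts at $y$ with $\omega$ distributed as $\mathbf P$. Its Dirichlet form is
$$\mathcal E(r)=\frac1{2|S|}\sum_{y\in Y}\sum_{s\in S}\mathbf E\bigl[\nabla r(\omega,y,s)^2;\ [o,s]\text{ open}\bigr],$$
where $\nabla r(\omega,y,s)=r(s^{-1}\omega,ys)-r(\omega,y)$.

The chain a.s. leaves every finite subset of $Y$. Indeed, the probability of never leaving has zero energy, so it is constant along $K$, and $K$ meets every plane. We freely use Dirichlet's principle: harmonic extension does not increase energy, and the probability of escape from a point of $Y$ is the energy of the corresponding hitting probability.

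For bounded $r$, put $\bar r(y):=\mathbf E_p\,r(\phi(o)^{-1}\omega,y)$.

**Lemma 4.1 (Averaging).**

*(i) We have $\sum_{y,s}(\bar r(ys)-\bar r(y))^2\le C\mathcal E(r)$.*

*(ii) Let $\Gamma_n\to\Gamma$, with arbitrary sets $Y_n$ and points $y_n\in Y_n$. Suppose that $|r_n|\le1$ and $\mathcal E(r_n)\to0$. Then for every local $f\in L^2$,*
$$\mathbf E[f\,r_n(\cdot,y_n)]-\mathbf E[f]\,\bar r_n(y_n)\to0.$$

*Proof.* By invariance, $\bar r(ys)-\bar r(y)$ is the expected sum of the increments of $x\mapsto r(x^{-1}\omega,yx)$ along $\gamma(o,s)$. On this path, $yx\in\{y,ys\}$. Apply Cauchy–Schwarz to each edge $e$, and use $\sum_e\mathbf P_p[e\in\gamma(o,s)]^{1/2}\le C$. Squaring and summing gives (i).

For (ii), put $R_n(z)=r_n(\phi(z)^{-1}\omega,y_n)$ for $z\in\mathbb Z^2$. By (2.1) and (2.2), the open distance from $\phi(o)$ to $\phi(z)$ is tight in $n$. So is the open distance from $o$ to $\phi(o)$ on $\{o\in K\}$. Since the energy tends to $0$, we have $r_n(\omega,y_n)-R_n(z)\to0$ in probability on $\{o\in K\}$. With $\hat f=f\mathbf 1_{o\in K}$, invariance gives
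$$\mathbf E_p[\hat f\,r_n(\cdot,y_n)]=\mathbf E_p[\hat f(z\omega)R_n(o)]+o(1).$$
Average over $z$ in a large box. By the ergodic theorem and (2.2), the average of $\hat f(z\omega)$ is close in $L^1$ to $\mathbf E_p\hat f$, uniformly for large $n$. ∎

A **form** is a function $A(\omega,s)$ satisfying $A(s^{-1}\omega,s^{-1})=-A(\omega,s)$. We regard it as an equivariant antisymmetric function on the oriented open edges of $K$. Put
$$\langle A,B\rangle:=\frac1{2|S|}\sum_s\mathbf E\bigl[A(\omega,s)B(\omega,s);\ [o,s]\text{ open}\bigr].$$
Examples are $\xi_a$, $\xi_b$, and the **gradients** $\nabla\chi(\omega,s)=\chi(s^{-1}\omega)-\chi(\omega)$ of bounded functions $\chi$. Define the **diffusivities** and their ratio by
$$D_i:=\inf_\chi\|\xi_i+\nabla\chi\|^2\quad(i=a,b),\qquad\alpha(\Gamma):=\frac{D_a}{D_a+D_b}.$$

Let $\theta_s$ be the sum over $x\in\Gamma$ of the unit flows along $\gamma(x,s)$. It is local, and $\|\theta_s\|\le C$ by (2.1). By mass transport,
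$$\langle\theta_s,A\rangle=\frac{1}{|S|\,\mathbf P_p[o\in K]}\,\mathbf E_p\sum_{e\in\gamma(o,s)}A(e).$$
So $\theta_s$ is orthogonal to gradients. Pairing $\xi_i+\nabla\chi$ with $\theta_i$ shows that $c\le D_i\le1$.

**Lemma 4.2 (Local Correctors and Flows).** *For each admissible $\Gamma$, $i\in\{a,b\}$ and $\epsilon>0$, there are a bounded local $\chi$ and a local form $\theta$ with the following properties in every admissible group close enough to $\Gamma$. The form $\theta$ is orthogonal to all gradients, and*
$$\|\xi_i+\nabla\chi-\theta\|<\epsilon,\qquad|\langle\theta,\xi_i\rangle-D_i|<\epsilon.$$

*Proof.* Given a closed path $\mathfrak c$ at $o$ and a bounded local $f$, sum the unit flows around the open translates $x\mathfrak c$ with weights $f(x^{-1}\omega)$. Let $\mathcal J$ be the span of these forms and the $\theta_s$. Each member of $\mathcal J$ is local and is orthogonal to gradients in all nearby groups.

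We show that, in $\Gamma$, every square-integrable $A\perp\mathcal J$ is a limit of gradients. This suffices. It gives the first inequality in $\Gamma$, and then in nearby groups by (2.2). Projecting onto the orthogonal complement of the gradients gives the second.

Such an $A$ sums to zero around open cycles in $K$. It is therefore the increment of a function $\Phi$ on $K$, defined up to a constant. Also,
$$B(x,s):=\Phi(\phi(xs))-\Phi(\phi(x))$$
is integrable with mean zero. Let $Q_n=[-n,n]^2\cap\mathbb Z^2$ and
$$\chi_n:=\Phi(o)-\frac1{|Q_n|}\sum_{z\in Q_n}\Phi(\phi(z)).$$
As $\mathbb Z^2$ is central, $\nabla\chi_n=A-B_n$, where $B_n(s)$ is the average of $B(z,s)$ over $Q_n$. By the ergodic theorem, $B_n\to0$ in probability. Let $\chi'_n$ be $\chi_n$ truncated at $\pm n^2$. Since $\mathbf E|\chi_n|=O(n)$, we have $\nabla\chi'_n\to A$ in probability. It remains to prove uniform integrability of the squares.

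Let $m_n(e)$ count the $z\in Q_n$ with $e\in\gamma(z,s)$. We claim that, outside an event of probability $o(n^{-4})$, all these detours lie within radius $2n$ and $\sum_em_n(e)^2\le Cn^2$. To see this, replace the detours by their approximations from (2.1), with $k=\lceil n^{1/100}\rceil$. The sum then has mean $O(n^2)$, depends on $O(n^2)$ edges, and changes by $O(k^6)$ when one edge is changed. The bounded differences inequality gives the claim.

On this event, Cauchy–Schwarz gives $B_n(s)^2\le Cn^{-2}\sum_eA(e)^2$. The sum is over the edges of the two joined planes within radius $2n$, with $A=0$ off $K$. Such averages are uniformly integrable, and $|\nabla\chi'_n|\le|A|+|B_n|$. Off this event, $|\nabla\chi'_n|\le2n^2$, which contributes $o(1)$ to the squared norm. ∎

A **leg** of type $i\in\{a,b\}$ and length $\ell$ is a sequence of distinct points $y_0,\dots,y_\ell\in Y$ such that $y_j=y_0i^{j}$ for all $j$, or $y_j=y_0i^{-j}$ for all $j$, and the other five generators fix its interior points. Its **weight** is $D_i/\ell$.

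A **star** consists of a finite connected set $B$ in the Schreier graph, its **hub**, and one leg $e$ beginning with each edge that leaves $B$. The hub and the interiors of the legs must be pairwise disjoint. The far ends $y_e$ must lie outside all of them. Write $c_e$ for the weights.

**Theorem 4.3 (Exit from a Star).** *Fix $C_0$. Consider stars with $|B|\le C_0$ and all lengths in $[h,C_0h]$, and functions with $|r|\le1$ and $\mathcal E(r)\le C_0/h$. Let $r_*$ be the value of $r$ when the chain first reaches a far end. As $h\to\infty$, uniformly in $\Gamma$, $Y$, the star and $r$:*

*(i) for $y\in B$, $\quad\mathbf E_yr_*=\sum_ec_e\bar r(y_e)\big/\sum_ec_e+o(1)$;*

*(ii) if $B=\{y\}$, then $\mathbf E_y[r_*;\text{ no return to }y\text{ before a far end}]=\sum_ec_e\bar r(y_e)+o(1/h)$.*

*Proof.* By compactness, it suffices to treat sequences with $h\to\infty$ along which the groups converge. Constants may now depend on $C_0$. Fix $\epsilon$, and take $\chi,\theta$ from Lemma 4.2 for the limit group and each type.

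Define $u$ to be $0$ on $B$, to be $(j+\chi(\omega))/\ell$ at the interior point $y_j$ of a leg of length $\ell$, and to be $1$ elsewhere. On legs that run in the negative direction, change the signs of $\xi=\xi_i$, $\chi$ and $\theta$.

Let $|w|\le1$ and $\mathcal E(w)=O(1/h)$. On a leg, $\ell\nabla u=\xi+\nabla\chi$ except at the two end edges, where it is bounded. By Cauchy–Schwarz, the contribution of the leg to $\ell\,\mathcal E(u,w)$ is
$$\sum_{j=1}^{\ell-1}\langle\theta,\nabla w(\cdot,y_j,\cdot)\rangle+O(\epsilon)+o(1).$$
The sum $\sum_j\nabla w(\omega,y_j,s)$ is the gradient of $\sum_jw(\omega,y_j)$, plus the boundary terms
$$\mathbf 1_{\xi(s)=1}\bigl(w(s^{-1}\omega,y_\ell)-w(s^{-1}\omega,y_1)\bigr)+\mathbf 1_{\xi(s)=-1}\bigl(w(s^{-1}\omega,y_0)-w(s^{-1}\omega,y_{\ell-1})\bigr).$$
The gradient is orthogonal to $\theta$. By Lemma 4.1, the boundary terms contribute $\langle\theta,\xi\rangle(\bar w(y_\ell)-\bar w(y_0))+o(1)$. By the same lemma, $\bar w$ is constant on $B$ up to $o(1)$. Consequently, for $y\in B$,
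$$\mathcal E(u,w)=\sum_ec_e\bigl(\bar w(y_e)-\bar w(y)\bigr)+\frac{O(\epsilon)+o(1)}h.\tag{4.1}$$

For (i), let $w$ be harmonic on the hub and the interiors of the legs, and equal to $r$ elsewhere. Then $\mathcal E(u,w)=-\mathcal E(1-u,w)=0$. Also $\mathbf E_yr_*=\mathbf Ew(\cdot,y)=\bar w(y)+o(1)$.

For (ii), let $w$ instead vanish at $y$ and be harmonic only on the interiors. Comparison with $r$ times a linear cutoff gives $\mathcal E(w)=O(1/h)$. Summation by parts shows that $\mathcal E(u,w)$ is the expectation in (ii).

In both cases, apply (4.1) and let $\epsilon\to0$. ∎

**Corollary 4.4 (The Chain of Hubs).** *Suppose that $Y$ consists of a bounded number of hubs of bounded size, an absorbing set, and legs of lengths in $[h,C_0h]$ joining distinct ones among these. Suppose that every hub is connected to the absorbing set. Start at a one-point hub, and list the successive hubs visited until absorption, omitting immediate repetitions.*

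*As $h\to\infty$, the law of this list is within $o(1)$ in total variation, uniformly in $\Gamma$, of the Markov chain that leaves each hub along a leg chosen proportionally to its weight. The same holds after conditioning on no return to the start before the far end of a leg is reached.*

*Proof.* Treat the absorbing set as one more hub. Given a word $B_0\dots B_j$, we construct a function with values in $[0,1]$ and energy $O(1/h)$ that equals, on $B_0$, the probability of following the word. For $j=0$, take $1$. Otherwise, take the function for $B_1\dots B_j$. Multiply it by the function that is $1$ on $B_1$, $0$ on the other hubs, and linear on legs. Then extend harmonically into the star of $B_0$.

Induction, Theorem 4.3(i) and Lemma 4.1(ii) give the asserted probability for each word. For the conditioned law, use Theorem 4.3(ii) in the first step. Finally, the absorption time of the limiting chain has uniformly exponential tails. ∎

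In the models $(S,1)$ and $(S',1)$, all gradients vanish, so $\alpha=1/(q+1)$ and $\alpha=1/2$, respectively.

**Theorem 4.5 (Percolation Changes $\alpha$).** *There are $q$ and $p_2<1$ such that for each $p\in(p_2,1)$, the values $\alpha(\Gamma)$ in the model $(S,p)$, over all admissible $\Gamma$, lie in a compact subinterval of $(0,1/(q+1))$.*

*Proof.* Put $\eta=1-p$ and $\hat D_i=|S|\,\mathbf P_p[o\in K]\,D_i$. For functions on all oriented edges, write $(A,B)=\frac12\sum_s\mathbf E_p[AB]$.

We first bound $\hat D_a$ from above. Take $q=w^2$ with $w$ a large integer. Define $\psi(b^jf)=(1-|j|/w)_+$ for $f\in F$, and $\psi=0$ off $\langle b\rangle F$. Put
$$g:=\mathbf 1_a-\mathbf 1_o-\frac{\psi}{15w}.$$
Let $\mathcal D$ denote the sum of squared increments over the edges of the Cayley graph, whose degree is $2q+14$. Then
$$\mathcal D(\mathbf 1_a-\mathbf 1_o)=4q+30,\qquad\mathcal D(\psi)\le30w^3,\qquad|\mathcal D(\mathbf 1_a-\mathbf 1_o,\psi)|\le2w+28.$$
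Thus $\mathcal D(g)\le4w^2+2w/15+O(1)$, with an absolute implied constant. On the other hand, $g_0:=g(a)-g(o)$ satisfies $qg_0^2\ge4w^2+4w/15$. We may therefore fix $w$ and $\varrho\in(1/q,1)$ so that $\mathcal D(g)\le g_0^2/\varrho$ for every $\Gamma$.

Use the corrector $\chi(\omega)=\lambda\sum g(x^{-1})$, summed over the $x$ for which $[x,xa]$ is closed. Since $\mathbf E_p\nabla\chi=0$,
$$(\xi_a+\nabla\chi,\xi_a+\nabla\chi)=1+\lambda^2\eta(1-\eta)\mathcal D(g).$$
Closed $a$-edges contribute at least $\eta(1+\lambda g_0)^2-O(\eta^2)$ to this, and they do not count in $\hat D_a$. Optimizing over $\lambda$ gives
$$\hat D_a\le1-\frac{\eta}{1-\varrho}+O(\eta^2).\tag{4.2}$$

Next we bound $\hat D_b$ from below. For an edge $e=[x,x']$ with $x'\in xbF$, consider the two families of paths
$$x\to xb^{-1}F\to xF\setminus\{x\}\to x',\qquad x\to xbF\setminus\{x'\}\to xb^2F\to x'.$$
Spread half a unit of flow uniformly over each family. This **bypass** avoids $e$ and has energy
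$$\frac12\Bigl(\frac1q+\frac1{q(q-1)}+\frac1{q-1}\Bigr)=\frac1{q-1}.$$

For each such $e$, choose a unit flow from $\phi(x)$ to $\phi(x')$ as follows. If both ends lie in cores, use $e$ when it is open, and otherwise use the bypass when that is entirely open. In the remaining cases, which have probability $O(\eta^2)$, use the detour.

The sum $\theta$ of these flows is supported on $K$ and is orthogonal to gradients. Mass transport gives $(\theta,\xi_b)=q=(\xi_b,\xi_b)$, so
$$(\theta,\theta)=q+(\theta-\xi_b,\theta-\xi_b).$$
Apart from corrections at the exceptional edges, $\theta-\xi_b$ is the sum over closed $e$ of the bypass minus $e$. That sum has squared norm $q\eta(1+1/(q-1))+O(\eta^2)$. By Minkowski's inequality and (2.1), the corrections have norm at most
$$C\sum_{k\ge1}k\min(\eta,e^{-ck})=o(\sqrt\eta).$$
Therefore
$$\hat D_b\ge\frac{q^2}{(\theta,\theta)}=q\Bigl(1-\frac{\eta}{1-1/q}-o(\eta)\Bigr).\tag{4.3}$$
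Since $\varrho>1/q$, (4.2) and (4.3) give $c\le D_a/D_b\le(1-c\eta)/q$ for small $\eta$, uniformly in $\Gamma$. ∎

## 5. Construction of the Groups

**The cross.** Let $\Omega$ be the union of two copies of $\mathbb Z$, horizontal and vertical, glued at their **center** $0$. Let $a$ shift the horizontal line by one step and fix all other points. Let $b$ do the same for the vertical line. Write $|y|$ for the distance to the center, and $\mathcal T_r$ for the first time that the chain is at distance $r$. The test function $(1-|y|/r)_+$ shows that, from the center,
$$\mathbf P[\text{no return to the center before }\mathcal T_r]\le4/r.\tag{5.1}$$

A **factor** consists of a finite group $L_j$, a finite-dimensional representation $M_j$, a nonzero vector $v_j\in M_j$, and **labels** $f_1,f_2,f_3:\Omega\to L_j$. Labels not mentioned are trivial, and different factors will label different points.

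Given a sequence of factors, put $L=\bigoplus_jL_j$. Let $M$ be the increasing union of the spaces
$$M_1\otimes\dots\otimes M_j\otimes v_{j+1}\otimes v_{j+2}\otimes\cdots,$$
and put $v=\bigotimes_jv_j$. Define permutations of $\Omega\times(M\rtimes L)$, acting on the right, as follows. The generators $a,b$ act on the first coordinate, and
$$(y,g)\sigma_i=(y,gf_i(y)),\qquad(y,g)\tau=\begin{cases}(y,gv)&y=0,\\(y,g)&y\ne0.\end{cases}$$
Let $\Gamma_0$ be the group they generate. It also acts on each $\Omega\times L_j$. The next two lemmas hold uniformly over all admissible groups that act on $\Omega\times L_j$ by these formulas.

**Bridges.** The bridge with parameters $(\ell,n)$, where $n^3>\ell$, has group $(\mathbb Z/n)^3$, the regular representation, and the vector $\mathbf 1_0$. At the points with $|y|=\ell$, the label $f_i$ is the $i$th standard generator.

**Lemma 5.1 (Bridges).** *Start the chain on $\Omega\times(\mathbb Z/n)^3$ at $(0,0)$.*

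*(i) The probability of visiting $(0,0)$ between $\mathcal T_\ell$ and $\mathcal T_{n^3}$ tends to $0$ as $\ell\to\infty$, uniformly in $n$.*

*(ii) If $\ell=0$, then the probability of no return to $(0,0)$ before $\mathcal T_{n^3}$ is at least a constant $c_0>0$ that depends only on $q$.*

*Proof.* Let $r$ be the probability of hitting $(0,0)$ before distance $n^3$. From $(y,0)$ with $|y|=\ell$, one can spread a unit flow uniformly over $\{y\}\times(\mathbb Z/n)^3$ with bounded energy. Sending it onward along the $n^3$ copies of a ray to distance $n^3$ costs at most $1$ more. By Lemma 4.1(i) and Cauchy–Schwarz,
$$\bar r(y,0)^2\le C\mathcal E(r).$$
If $\ell=0$, the left side is $1$, which gives (ii). If $\ell>0$, then $\mathcal E(r)\le4/\ell$. Now apply Theorem 4.3(i) to the star with hub $(0,0)$ and four legs of length $\ell$. ∎

**Filters.** Take $d,T,\Lambda,V,W$ from Theorem 3.1, with $N=2^m$ and $m\ge2d$. Let $\mathsf D\subset GL_2(\mathbb F_3)$ be the group of order $8$ generated by
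$$\mathsf x=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\mathsf z=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
The group $\Pi=\mathsf D^m$ acts on $E=(\mathbb F_3^2)^{\otimes m}$. Up to sign, its elements act as the $N^2$ Pauli matrices, which form a basis of $\operatorname{End}(E)$.

The filter has group $\Pi\times\Lambda$, representation $E\otimes V$, and vector $v_*=\sum_{j=1}^Nu_j\otimes w_j$, where $(u_j)$ and $(w_j)$ are bases of $E$ and $W$. Thus, for uniform $\pi\in\Pi$, the vector $\pi v_*$ is, up to sign, uniform in a basis of $E\otimes W$.

The labels depend on two further integers $R,h$. Going out from the center, each of the four rays contains, in order:

1. A leg of length $h$.
2. A **near block** of $m$ points. At the $j$th point, $f_1$ and $f_2$ are $\mathsf x$ and $\mathsf z$ in the $j$th copy of $\mathsf D$. If $j\le2d$, then $f_3$ is the reflection $x\mapsto-x$ in coordinate $j$.
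3. A leg of length $Rh$.
4. A **far block** of $d$ points. At the $j$th point, $f_3$ is the reflection $x\mapsto1-x$, in coordinate $j$ on horizontal rays and in coordinate $d+j$ on vertical rays.
5. A leg of length $(T-1)Rh$, ending at distance $\ell:=h+TRh+m+d-2$.

Start the chain on $\Omega\times(\Pi\times\Lambda)$ at the center with the identity. Let $U'$ be the sum of $\lambda W$ over its states $(0,(\pi,\lambda))$ at times in $[1,\mathcal T_\ell)$. Put
$$\Delta:=\dim(W+U')-\dim U'.$$

**Lemma 5.2 (Filters).** *Suppose that $R\ge T/\epsilon$. The following hold for all large $h$.*

*(i) If $\alpha(\Gamma)\in I$, then with probability at least $1-R/N^2-3\epsilon$, the vector $v_*$ is outside the span of the vectors $gv_*$, where $(0,g)$ ranges over the states at the center between $\mathcal T_h$ and $\mathcal T_\ell$.*

*(ii) If $\alpha(\Gamma)\in J$, then $\mathbf E\Delta\le9\epsilon N/(Rh)$.*

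*Proof.* Apply Corollary 4.4 with absorbing set $\{|y|\ge\ell\}$. The hubs are the points $(0,g)$, and the products of a block with a left coset of the subgroup generated by its labels.

The limiting chain goes from the center to a horizontal near block with probability $\alpha$, and otherwise to a vertical one. From a near block, it goes outward with probability $1/(R+1)$. From a far block, it is absorbed with probability $1/T$. On leaving a block, its group coordinate is multiplied on the right by an independent uniform element of that block's subgroup. For near blocks, this subgroup is $\Pi\times\Lambda_0$.

In the limiting chain, let $\kappa$ be the number of returns to the center before the first far block. Then $\mathbf E\kappa=R$ and $\mathbf P[\kappa=0]=1/(R+1)$. Let $U$ be the sum of $\lambda W$ over visits to the center after the first far block. It is independent of $\kappa$.

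The number $\nu$ of visits to far blocks is geometric with mean $T$. Outside an event of probability $T/R\le\epsilon$, consecutive such visits are separated by a visit to the center. Near blocks do not change $\lambda(0)$. A near block followed by a far block changes it by $(\zeta,0)$ or $(0,\zeta)$, according to the ray. Hence $U$ can be coupled with $\sum_{1\le j<\nu}W_{Z_j}$ with error probability at most $\epsilon$.

For (i), let $\Sigma$ be spanned by $E\otimes(W\cap U)$ and the vectors $gv_*$ from the first $\kappa$ returns. These vectors and $v_*$ lie in $E\otimes W$, while the later vectors lie in $E\otimes U$. So if $v_*$ is in the span in question, then $v_*\in\Sigma$.

The first near block makes the law of $\Sigma$ invariant under $\Pi$. A subspace contains no more members of a basis than its dimension. Therefore
$$\mathbf P[v_*\in\Sigma]\le\frac{\mathbf E\dim\Sigma}{N^2}\le\frac R{N^2}+2\epsilon.$$
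Passing from the limiting chain to the actual one costs $o(1)$.

For (ii), we have $\Delta=0$ if the chain returns to the center before $\mathcal T_h$. Condition on the complementary event, whose probability is at most $4/h$. In the limiting chain, $\Delta=0$ when $\kappa\ge1$, and otherwise $\Delta=N-\dim(W\cap U)$. The conditional expectation is thus at most $2\epsilon N/(R+1)+o(1)$. ∎

**Choice of parameters.** Fix two models and disjoint compact intervals $I,J\subset(0,1)$. Assume that, for every admissible group, $\alpha\in I$ in the first model and $\alpha\in J$ in the second.

The factors are, in order, bridge $0$, filter $1$, bridge $1$, filter $2$, and so on. Bridge $k$ has parameters $(\ell_k,n_k)$, where $\ell_0=0$. Filter $k$ has $h=h_k:=n_{k-1}^3$ and ends at $\ell_k$. Put $\delta_k=c_02^{-k}/10$. At step $k\ge1$, make the following choices.

First, let $B_k$ be the product of the dimensions of the factors preceding bridge $k-1$; these have already been chosen. Apply Theorem 3.1 with
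$$\epsilon_k:=\delta_k^2/B_k.$$
Take $N_k=2^{m_k}$ so large that the theorem applies, $m_k\ge2d_k$, and
$$R_k:=\lfloor\delta_kN_k^2\rfloor\ge T_k/\epsilon_k.$$

Next, let $A_k$ be the product of $B_kN_k\dim V_k$, the number $1+T_kR_k+m_k+d_k$, and the orders of the groups of filter $k$ and of all factors preceding bridge $k-1$. Choose $n_{k-1}\ge3$ so large that Lemma 5.2 holds for filter $k$ in both models, the probability in Lemma 5.1(i) is at most $\delta_k$ for $\ell=\ell_k$ in the first model, and
$$h_k\ge(kA_k)^2,\qquad h_k>\ell_{k-1}+\ell_{k-1}^3.\tag{5.2}$$
These choices are not circular, because the lemmas are uniform in the group, and Lemma 5.1 is uniform in $n$.

The resulting group $\Gamma$ is admissible. The exponent sums are read from the action far out on $\Omega$. The twelve elements are distinct because $n_0\ge3$ and $v\ne-v$.

It is also elementary amenable. All factor groups are metabelian, so the kernel of the action of $\Gamma_0$ on $\Omega$, which lies in $(M\rtimes L)^\Omega$, is solvable. The image is an extension of $\mathbb Z^2$ with locally finite kernel.

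## 6. Speed and Entropy

**Theorem 6.1 (Separating Two Models).** *There is an absolute $p_0\in(p_2,1)$ such that, if both models have $p>p_0$, the group of Section 5 has the following property. In the first model, a.s. the infinite cluster has positive speed and is not Liouville. In the second, a.s. it has zero speed and is Liouville.*

Place a **token** at $(y,1)$ for each $y\in\Omega$, and move all tokens by $X_t$. Their states, together with the coordinate in $F\times\mathbb Z^2$, determine $X_t$ and are determined by it. At each time, exactly one token is at the center. If its $L$-coordinate is $g$, call $g\cdot v\in M$ its **current vector**. A step $\tau^{\pm1}$ adds plus or minus this vector to its $M$-coordinate. By stationarity, the future of the token that is at the center at a given time has the same law as at time $0$, up to left multiplication.

*Proof of positive speed in the first model.* Follow the token that starts at the center. By Lemmas 5.1 and 5.2(i), with probability at least $c_0-5\sum_k\delta_k=c_0/2$, all the following hold at its visits to the center:

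- At times in $[1,\mathcal T_{h_1})$, its coordinate in bridge $0$ is nonzero.
- For each $k\ge1$, the vectors in filter $k$ at times in $(\mathcal T_{h_k},\mathcal T_{\ell_k})$ do not span the initial vector of that filter.
- For each $k\ge1$, at times in $(\mathcal T_{\ell_k},\mathcal T_{h_{k+1}})$, its coordinate in bridge $k$ is nonzero.

On this event, each factor has a linear functional that equals $1$ on its initial vector and vanishes at all visits in the corresponding time interval. The tensor product of these functionals is well defined on $M$. It equals $1$ on $v$ and vanishes on the current vector at every later visit. So $v$ is outside the span of those vectors.

Fix $t$. Call $j\le t$ **fresh** if the $j$th step is $\tau^{\pm1}$ and the current vector of the token at the center is outside the span of its current vectors at visits in $(j,t]$. Given the environment at time $j$, the past and future are independent. By reversibility,
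$$\mathbf P[j\text{ is fresh}]\ge\frac2{|S|}\Bigl(\frac{c_0}2-C(1-p)\Bigr).\tag{6.1}$$

Let $\Theta$ be the sequence of the first $t$ increments, with the signs of the letters $\tau^{\pm1}$ erased. It determines all current vectors, and hence the fresh times. The fresh vectors of any one token are linearly independent. Therefore $\Theta$, the signs that are not fresh, and $X_t$ together determine the whole path.

Let $o(1)$ denote quantities that tend to $0$ as $p\to1$, uniformly in $\Gamma$ and $t$, and vanish at $p=1$. The entropy of the path is at least
$$tH(X_1\mid\omega)=t(\log|S|-o(1)).$$
By subadditivity,
$$H(\Theta)\le t\Bigl(\log|S|-\frac{2\log2}{|S|}+o(1)\Bigr).$$
The expected number of steps $\tau^{\pm1}$ is at most $2t/|S|$, and each sign that is not fresh costs at most $\log2$. Combining these facts with (6.1) yields
$$\frac{H(X_t)}t\ge\frac{c_0\log2}{|S|}-o(1).$$
Choose $p_0$ so that the right side is positive for $p>p_0$, and apply Lemma 2.1. ∎

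*Proof of zero speed in the second model.* Fix $k$, drop it from the parameters of filter $k$, and take $t=\ell^3$. By (5.2), $h\le\ell\le h^2$. We bound $H(X_t)$ by the expected length of a description of $X_t$.

Let $\mathcal N$ be the number of tokens that visit the center by time $t$. After its last such visit, a token either reaches distance $r$ before returning, or is within distance $r$ at time $t$. By (5.1) with $r=\lceil\sqrt t\,\rceil$,
$$\mathbf E\mathcal N\le4(t+1)/r+4r+1\le C\sqrt t.$$
Until it first reaches the center, a token is displaced by $\xi_a(X_j)$ or $\xi_b(X_j)$, according to its line. So each exponent sum takes at most $\mathcal N$ values. Call a token **inner** if it comes within distance $\ell$ of the center by time $t$. There are at most $\mathcal N+4\ell$ inner tokens.

The description has four parts.

*(a) Tokens that are not inner.* Record the coordinate of $X_t$ in $F\times\mathbb Z^2$ and its two exponent sums. Map $\sigma_1,\sigma_2,\sigma_3$ into $\mathsf D\times\mathbb Z^3$, with first coordinates $\mathsf x,\mathsf z,1$ and second coordinates the standard basis. For each $i\in\{a,b\}$ and each value taken by $\xi_i$, record the ordered product of the images of the $\sigma$-letters used while $\xi_i$ had that value. This costs $O(\mathcal N\log t)$.

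By (5.2), a token that is not inner meets at most one block or labelled point of a bridge. Labels at different points of a block commute, and the labels at each point factor through the above map. The record therefore determines the final state of the token, whose $M$-coordinate is zero.

*(b) Inner tokens, apart from their $M$-coordinates.* Record their initial points, final points and $L$-coordinates. They meet no factor after bridge $k$. Their coordinate in that bridge is represented by a point of $[-t,t]^3$, and the earlier factors have total order at most $A_kh\le t$. This costs $O((\mathcal N+\ell)\log t)$.

*(c) Subspaces.* Cut the visits of each token to the center into **epochs**, separated by its visits to distance $\ell$. During an epoch, its coordinate $z$ in bridge $k$ is constant. For each epoch that has begun by time $t$, record $z$ and the successive values of $\lambda(0)$ in filter $k$ at the visits up to time $t$.

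Apart from the first entry for each token, a new entry requires an excursion from the center to distance $h$. By (5.1), the expected cost is $O((\sqrt t+t/h)\log t)$. For each epoch, this record determines $U:=\sum\lambda W$, summed over those visits.

*(d) Vectors.* The sum of the vectors added during an epoch, up to time $t$, lies in
$$M_{<}\otimes(E\otimes U)\otimes\mathbf 1_z\otimes(\text{the initial vectors of all later factors}).$$
Here $M_<$ is the tensor product of the factors before filter $k$, so $\dim M_<=B_kh$. Recording this sum costs $O(B_khN\dim U)$.

Let $\Delta^{(j)}$ be the dimension that $\lambda W$ at the visit at time $j$ adds to the sum over all later visits of the same epoch. It has the law of $\Delta$ in Lemma 5.2. Each token has at most one epoch that is unfinished at time $t$. Telescoping gives
$$\mathbf E\sum_{\text{epochs}}\dim U\le\sum_{j=0}^t\mathbf E\Delta^{(j)}+\mathbf E\mathcal N\,\dim V\le\frac{9\epsilon N(t+1)}{Rh}+C\sqrt t\,\dim V.$$

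The four parts determine $X_t$. Adding their costs, we obtain
$$\frac{H(X_t)}t\le C\Bigl(\frac{\log t}{\sqrt t}+\frac{\log t}h+\frac{B_k\epsilon N^2}R+\frac{A_kh}{\sqrt t}\Bigr).$$
The first two terms tend to $0$ as $k\to\infty$, since $\log t\le6\log h$. The third is at most $2\delta_k$. The fourth is at most $A_k/\sqrt h\le1/k$. Thus $\liminf H(X_t)/t=0$, and Lemma 2.1 applies. ∎

*Proof of Theorems 1.1–1.3.* By Theorem 4.5, the values of $\alpha$ in the models $(S,p)$ and $(S,1)$ lie in disjoint compact intervals when $p_0<p<1$. Theorem 6.1, applied to these models in the two possible orders, gives Theorems 1.1 and 1.2. Applied to $(S,1)$ and $(S',1)$, where $\alpha$ is $1/(q+1)$ and $1/2$, it gives Theorem 1.3. ∎

**Remark 6.2.** Since $S\subset S'$ and either order is allowed, adding generators can create the Liouville property and can destroy it.

The groups in Theorems 1.1 and 1.2 depend on $p$, and all our groups involve choices at infinitely many scales.

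**Question 6.3.** Do Theorems 1.1–1.3 hold with finitely presented groups?
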